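\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\qfor}{\quad\text{for }}
\newcommand{\capa}{\operatorname{cap}}

\begin{document}

\title[Fast escaping sets of full dimension]{Quasiregular maps for which the fast escaping set has full Hausdorff dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the fast escaping set of every quasiregular map of $\R^d$ of transcendental type and finite order has Hausdorff dimension $d$. More generally, if $q\geq1$ and $\log\log M(r,f)\leq(\log r)^{q+o(1)}$, then the dimension is at least $1+(d-1)/q$. In the plane this bound is best possible. The packing dimension is $d$ whatever the growth. If there is no hollow quasi-Fatou component, then the same holds for the fast escaping part of the Julia set.
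\end{abstract}
\maketitle

\section{Introduction}

Suppose that $d\geq2$ and that $f:\R^d\to\R^d$ is a quasiregular map of \emph{transcendental type}, that is, with an essential singularity at infinity. The transcendental entire functions are the maps of this kind with $d=2$ and dilatation one. We write $M(r,f)=\max_{|z|=r}|f(z)|$, and $M^n(r,f)$ for the $n$th iterate of $r\mapsto M(r,f)$. The \emph{fast escaping set} is
$$A(f)=\{z:\text{for some }\ell\in\mathbb N,\ |f^{n+\ell}(z)|\geq M^n(R,f)\text{ for all }n\in\mathbb N\},$$
where $R$ is so large that $M^n(R,f)\to\infty$. For entire functions this set goes back to \cite{BH}; see also \cite{RS12}. Bergweiler, Drasin and Fletcher \cite{BDF} showed that, in the quasiregular case too, $A(f)$ is independent of $R$, is not empty, and has only unbounded components. Hence its Hausdorff dimension $\dim_HA(f)$ is at least one.

Following \cite{BN}, the \emph{Julia set} $J(f)$ consists of the points $z$ such that $\R^d\setminus\bigcup_{n\geq1}f^n(U)$ has conformal capacity zero for every neighbourhood $U$ of $z$. It is closed, non-empty and completely invariant, and for entire functions it is the usual Julia set. The components of its complement are the \emph{quasi-Fatou components}. Such a component is \emph{hollow} if its own complement has a bounded component \cite{NS}. In the plane, hollow means multiply connected.

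McMullen \cite{McM} proved that the Julia sets of exponential maps have dimension two, and much later work asks how far the growth of a function alone forces its Julia and escaping sets to be large. Recall that $f$ has \emph{finite order} if $\log\log M(r,f)=O(\log r)$. A coarser measure of growth is
$$q(f)=\max\left\{1,\ \limsup_{r\to\infty}\frac{\log\log\log M(r,f)}{\log\log r}\right\},$$
which is equal to one for all maps of finite order. Let $\mathcal B$ be the class of transcendental entire functions with a bounded set of singular values. Bara\'nski \cite{Bar} and Schubert \cite{Sch} obtained dimension two for functions of finite order in $\mathcal B$. Bergweiler, Karpi\'nska and Stallard \cite{BKS} strengthened this as follows.

\begin{theorem}\label{BKSth}
If $f\in\mathcal B$ and $q(f)<\infty$, then $\dim_HJ(f)\geq1+1/q(f)$.
\end{theorem}

Outside $\mathcal B$, Bergweiler and Karpi\'nska \cite{BK} obtained dimension two under a regularity condition on $M(r,f)$. Sixsmith \cite{Six} proved that $\dim_HA(f)=2$ for functions of genus zero whose zeros lie in a sector of opening less than $\pi$. All these proofs rest on distortion theorems for univalent functions.

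Far less is known for quasiregular maps. Full dimension has been obtained for explicit examples, such as Zorich maps \cite{B10}. Bergweiler and Tsantaris \cite{BT} showed that $\dim_HA(f)$ can take every value in $[1,3]$ when $d=3$, and estimated $\dim_HJ(f)$ under a lower bound on the growth. We know of no earlier growth condition which gives $\dim_HA(f)>1$ for quasiregular maps in general.

We show that an upper bound on the growth is all that is needed, in every dimension and for every dilatation.

\begin{theorem}\label{main}
Suppose that $f:\R^d\to\R^d$ is a quasiregular map of transcendental type, and that $q(f)<\infty$. Then
$$\dim_HA(f)\geq1+\frac{d-1}{q(f)}.$$
If $f$ has no hollow quasi-Fatou component, then the same bound holds for $J(f)\cap A(f)$.
\end{theorem}

\begin{corollary}\label{cor}
Suppose that $f:\R^d\to\R^d$ is a quasiregular map of transcendental type and finite order. Then $\dim_HA(f)=d$. If $f$ has no hollow quasi-Fatou component, then $\dim_H(J(f)\cap A(f))=d$.
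\end{corollary}

The same construction determines the packing dimension $\dim_P$, with no restriction on the growth.

\begin{theorem}\label{packing}
Suppose that $f:\R^d\to\R^d$ is a quasiregular map of transcendental type. Then $\dim_PA(f)=d$. If $f$ has no hollow quasi-Fatou component, then $\dim_P(J(f)\cap A(f))=d$.
\end{theorem}

\begin{remark}
For entire functions, Theorem~\ref{main} contains Theorem~\ref{BKSth} and the dimension results of \cite{BK} and \cite{Six}, since functions in $\mathcal B$ and those considered in \cite{BK} have no multiply connected Fatou components. Theorem~\ref{packing} extends results of Rippon and Stallard \cite{RS05} for the class $\mathcal B$, and of Bergweiler \cite{B12} for entire functions which do not grow too slowly. Compare the question on the packing dimension of escaping sets in \cite[Section 9]{BR}.
\end{remark}

\begin{remark}
When $d=2$, Stallard's examples \cite{Sta} show that the bound in Theorem~\ref{main} is attained for every value of $q(f)$; see \cite{BKS}. When $d\geq3$ and $1<q(f)<\infty$, we have not shown that it is attained. The hypothesis on hollow components cannot be omitted, since Bishop's entire function with $\dim_HJ(f)=1$ \cite{Bis} has finite order.
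\end{remark}

\begin{remark}
The main difficulty is that the dilatation of $f^n$ can be as large as $K^n$, where $K$ is that of $f$. The distortion estimates for $f^n$ then have exponents which decay geometrically with $n$, and they are of no use if $f$ grows slowly. Moreover, $\log M(r,f)$ need not be convex in $\log r$ \cite{BDF}. We therefore use no inverse branches at all. We work with $\log|f^n|$ on round balls, using only estimates whose constants are \emph{polynomial} in the dilatation. Each stage of the construction then loses a factor of the form $C^n$. Because $\log M^n(R,f)$ grows faster than any geometric sequence, we can postpone each stage until its gain outweighs this loss. The use of nested sets and a mass distribution comes from \cite{McM}. The idea of keeping orbits away from radii of irregular growth comes from \cite{BKS}.
\end{remark}

Section~\ref{Sdefs} fixes the notation. Three lemmas are stated in Section~\ref{Slemmas}, and Theorems~\ref{main} and~\ref{packing} are deduced in Section~\ref{Sproof}. Sections~\ref{Sgrowth}, \ref{Sfill} and~\ref{Sbuild} contain the proofs of the lemmas.

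\section{Definitions and assumptions}\label{Sdefs}

A continuous map $g\in W^{1,d}_{\rm loc}(\R^d,\R^d)$ is \emph{$Q$-quasiregular} if, almost everywhere,
$$\frac1Q\max_{|\nu|=1}|Dg\,\nu|^d\leq\det Dg\leq Q\min_{|\nu|=1}|Dg\,\nu|^d.$$
Our general reference is \cite{Ric}. From now on $f$ is a fixed $K$-quasiregular map of transcendental type, so that $f^n$ is $K^n$-quasiregular.

Open balls and spheres are denoted by $B(z,r)$ and $S(z,r)$. The \emph{double} of $B=B(z,r)$ is $2B=B(z,2r)$. We write $|X|$ for the Lebesgue measure of a subset $X$ of $\R$ or $\R^d$. For a function $u$ we put
$$u^*(z,t)=\max\{u(\xi):|\xi-z|\leq t\}.$$

Suppose that $g$ is non-constant and $Q$-quasiregular, and let $u=\log|g|$. Since $g$ is open, $u^*(z,t)$ is attained on $S(z,t)$, and it is continuous and strictly increasing in $t$. We call this the maximum principle. Away from the zeros of $g$, the function $u$ is \emph{$\mathcal A$-harmonic} \cite[Chapter 14]{HKM}. That is, it is a weak solution of $\operatorname{div}\mathcal A(z,\nabla u)=0$, where $\mathcal A$ is the pull-back under $g$ of the $d$-Laplace operator. This operator is defined on all of $\R^d$, and satisfies
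\begin{equation}\label{structure}
\mathcal A(z,\nu)\cdot\nu\geq|\nu|^d/Q\quad\text{and}\quad|\mathcal A(z,\nu)|\leq Q|\nu|^{d-1}.
\end{equation}

We measure sizes on a logarithmic scale, and set
$$u_n=\log|f^n|,\qfor n\geq0,\qquad\text{and}\qquad\varphi(x)=\log M(e^x,f),\qfor x\in\R.$$
By the maximum principle,
\begin{equation}\label{upper}
u_n(z)\leq x\quad\text{implies}\quad u_{n+k}(z)\leq\varphi^k(x),
\end{equation}
and likewise with strict inequalities. Let $\Phi$ be the function which agrees with $\varphi$ at the integers and is linear between them. Then $\Phi$ is strictly increasing and
\begin{equation}\label{interp}
\Phi(x-1)\leq\varphi(x)\leq\Phi(x+1).
\end{equation}
By \cite[Lemma 3.4]{B06},
\begin{equation}\label{superlinear}
\varphi(x)/x\to\infty\quad\text{and}\quad\Phi(x)/x\to\infty\quad\text{as }x\to\infty.
\end{equation}

\section{Lemmas required for the proofs of Theorems~\ref{main} and~\ref{packing}}\label{Slemmas}

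The first lemma shows that $\Phi$ is a good model for the growth of the iterates. It also provides a set $G$ of levels whose whole $\Phi$-orbits avoid the places where $\Phi$ grows abruptly.

\begin{lemma}\label{growthlemma}
There exist $c_0\in(0,1]$ and $x_1\geq2$ such that, for $x\geq x_1$ and $k\geq0$, we have $\Phi(x)\geq2x$,
\begin{gather}
\Phi^k(x+1)-\Phi^k(x)\geq c_0^k\,\frac{\Phi^k(x)}{2x},\label{expand}\\
\Phi^k(x-2)\leq\varphi^k(x)\leq\Phi^k(x+2),\label{shadow}
\end{gather}
and the sphere $S(0,e^x)$ meets the set
\begin{equation}\label{Ydef}
Y_0=\{z\neq0:u_j(z)\geq\Phi^j(\log|z|-4)\text{ for all }j\geq0\}.
\end{equation}
There is also an unbounded closed set $G\subset[x_1,\infty)$ such that $\Phi(G)\subset G$ and
\begin{equation}\label{dense}
|G\cap[a,a+t]|\geq3t/4,\qfor a\in\Phi(G),\ t>0.
\end{equation}
If $q(f)<p<\infty$, then $G$ can be chosen so that, in addition,
\begin{equation}\label{regular}
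\Phi(y+t)\leq\Phi(y)\exp(ty^{p-1}),\qfor y\in G,\ 0<t<y.
\end{equation}
\end{lemma}

The second lemma concerns a single quasiregular map, and takes the place of the Koebe and Ahlfors theorems. It says that a ball on which $\log|g|$ varies by about $L$ is well filled by balls, about $L$ times smaller, on which $\log|g|$ varies by a moderate amount. It is essential that $b$ does not depend on $Q$.

\begin{lemma}\label{filllemma}
There exists $b=b(d)\geq1$ with the following property. Suppose that $Q\geq2$, that $g:\R^d\to\R^d$ is non-constant and $Q$-quasiregular, and that $u=\log|g|$. Suppose that $D$ is a ball of radius $R$, that $a\in\R$, that $L\geq Q^b$, that $G\subset\R$ is measurable, and that:
\begin{enumerate}[(a)]
\item $u\leq a+2L$ on $D$;
\item $D$ contains a ball of radius $R/Q$ on which $u\leq a+L/2$;
\item $D$ contains a ball $B(\zeta,R/Q)$ with $u(\zeta)\geq a+L$;
\item $|G\cap[a+L/2,a+L]|\geq L/4$.
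\end{enumerate}
Then there exist $r'\leq Q^bR/L$ and at least $Q^{-b}(R/r')^d$ balls of radius $r'$ whose doubles are pairwise disjoint and lie in $D$. For each of these balls $B(z,r')$ there exists $x'\in G\cap[a+L/2,a+L]$ such that:
\begin{enumerate}[(i)]
\item $u^*(z,r'/12)\leq x'-2$;
\item if a set $Y$ meets $S(0,e^y)$ for all $y\geq a$, then there exists $\xi\in B(z,r'/2)$ with $g(\xi)\in Y$ and $u(\xi)\geq x'+5$;
\item $u^*(z,r')\leq x'+Q^b$.
\end{enumerate}
\end{lemma}

The third lemma is obtained by applying the second repeatedly, to suitable iterates of $f$.

\begin{lemma}\label{Elemma}
Suppose that $1<s<d$. Then there exist a compact set $E\subset A(f)$, a probability measure $\mu$ on $E$ and a constant $C$ such that:
\begin{enumerate}[(i)]
\item for each $z\in E$, we have $\mu(B(z,t))\leq Ct^s$ for a sequence of values of $t$ tending to zero;
\item if $q(f)<\infty$ and $s<1+(d-1)/q(f)$, then $\mu(B(z,t))\leq Ct^s$ for all $z\in E$ and $0<t\leq1$;
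\item if $J(f)$ meets $S(0,r)$ for all large $r$, then $E\subset J(f)$.
\end{enumerate}
\end{lemma}

\section{Proofs of Theorems~\ref{main} and~\ref{packing}}\label{Sproof}

We use the mass distribution principle in the following form \cite[Proposition 2.3]{Fal}.

\begin{lemma}\label{mass}
Suppose that $\mu$ is a probability measure on a compact set $E\subset\R^d$. If
$$\liminf_{t\to0}\frac{\log\mu(B(z,t))}{\log t}\geq s,\qfor z\in E,$$
then $\dim_HE\geq s$. If this holds with $\limsup$ in place of $\liminf$, then $\dim_PE\geq s$.
\end{lemma}

Let $E$ be as in Lemma~\ref{Elemma}. By Lemma~\ref{mass} we have $\dim_PE\geq s$, and also $\dim_HE\geq s$ if $s<1+(d-1)/q(f)$. Letting $s$ increase gives the statements about $A(f)$ in both theorems.

Now suppose that $f$ has no hollow quasi-Fatou component, and take $z_0\in J(f)$. If $r>|z_0|$ and $S(0,r)$ did not meet $J(f)$, then this sphere would lie in a quasi-Fatou component $U$. The component of $\R^d\setminus U$ containing $z_0$ would be bounded, which is a contradiction. Hence $E\subset J(f)\cap A(f)$, by Lemma~\ref{Elemma}(iii), and the remaining statements follow. Corollary~\ref{cor} is a special case of Theorem~\ref{main}.

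\section{Proof of Lemma~\ref{growthlemma}}\label{Sgrowth}

We need two known results. The first is Maz'ya's estimate for potentials \cite[Lemma 6.21]{HKM}; here $\capa$ denotes conformal capacity. The second follows at once from \cite[Theorem 1.4]{BDF}.

\begin{lemma}\label{mazya}
Suppose that $\mathcal A$ satisfies \eqref{structure}, that $F$ is a compact subset of a ball $B$, and that $h$ is the $\mathcal A$-potential of $F$ in $2B$. Then, with $c=c(d,Q)>0$,
$$h\geq c\left(\frac{\capa(2B,F)}{\capa(2B,B)}\right)^{1/(d-1)}\quad\text{on }B.$$
\end{lemma}

\begin{lemma}\label{BDFlemma}
If $0<\eta<1$, then $M(r,f^k)\geq M^k(\eta r,f)$ for all sufficiently large $r$ and all $k\in\mathbb N$.
\end{lemma}

Let $x\geq1$. Apply Lemma~\ref{mazya} to the operator associated with $f$, with $F=\overline{B(0,1)}$ and $2B=B(0,e^x)$. The potential $h$ is $\mathcal A$-harmonic in the ring $1<|z|<e^x$, with boundary values $1$ on the inner sphere and $0$ on the outer sphere. Since $\log|f|$ tends to $-\infty$ at the zeros of $f$, the comparison principle gives
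$$\log|f|\leq\varphi(x)-(\varphi(x)-\varphi(0))h$$
in this ring. The capacity of a ring with radii $r<r'$ is a constant multiple of $(\log r'/r)^{1-d}$. Hence $h\geq c(\log2)/x$ on $B$, which contains $S(0,e^{x-1})$. Therefore
$$\varphi(x)-\varphi(x-1)\geq c(\log2)\frac{\varphi(x)-\varphi(0)}x.$$
Taking $x$ to be an integer and using \eqref{superlinear}, we obtain $c_0\in(0,1]$ such that
\begin{equation}\label{slope}
\Phi'(x)\geq c_0\Phi(x)/x\geq2,
\end{equation}
for all large $x$ which are not integers. We also have $\Phi(x)\geq2x$ and $\varphi(x)\geq2x$ for large $x$. The chain rule now gives $(\Phi^k)'(x)\geq c_0^k\Phi^k(x)/x$ almost everywhere, and \eqref{expand} follows on integrating.

By \eqref{interp} and \eqref{slope}, for large $x$ we have
$$\Phi(x-2)\leq\varphi(x)-2\quad\text{and}\quad\varphi(x)+2\leq\Phi(x+2).$$
By induction these inequalities hold with $\Phi^k$ and $\varphi^k$ in place of $\Phi$ and $\varphi$. This proves \eqref{shadow}.

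For large $x$, the compact sets $\{z\in S(0,e^x):u_k(z)\geq\varphi^k(x-2)\}$ are non-empty, by Lemma~\ref{BDFlemma} with $\eta=e^{-2}$. They decrease with $k$, by \eqref{upper}. By \eqref{shadow}, their intersection lies in $Y_0$. We now fix $x_1$ so large that all of the above holds for $x\geq x_1$.

If \eqref{regular} is not required, then we take $G=[x_1,\infty)$. Otherwise, put $\psi=\log\Phi$, and choose $\alpha\in(0,1/2]$ such that $0\leq\psi(x)\leq x^{p-\alpha}$ for large $x$. Put $N=10\cdot4^p$, and let $x_2\geq x_1$ be large. We call a measurable set $Z\subset[x_2,\infty)$ \emph{sparse} if
$$|Z\cap[X,2X]|\leq NX^{1-\alpha},\qfor X\geq x_2.$$

Let $Z_0$ be the set of $y\geq x_2$ such that $\psi(y+t)-\psi(y)>ty^{p-1}$ for some $t\in(0,y)$. The set $Z_0\cap[X,2X]$ is covered by intervals $I\subset[X,4X]$ over which $\psi$ increases by more than $|I|X^{p-1}$. By Vitali's covering lemma,
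\begin{equation}\label{Z0}
|Z_0\cap[X,2X]|\leq5\psi(4X)X^{1-p}\leq\tfrac12NX^{1-\alpha}.
\end{equation}

For a sparse set $Z$, put
$$\widehat Z=\{y\geq x_2:|Z\cap[y,y+t]|>t/4\text{ for some }t>0\}.$$
If $t\geq y\geq x_2$ and $x_2$ is large, then summing over dyadic intervals gives $|Z\cap[y,y+t]|\leq8Nt^{1-\alpha}\leq t/4$. So only values $t<y$ matter in this definition, and Vitali's lemma gives
$$|\widehat Z\cap[X,2X]|\leq20|Z\cap[X,4X]|\leq60NX^{1-\alpha},\qfor X\geq x_2.$$
It follows from \eqref{slope} that, for $X\geq x_2$,
\begin{equation}\label{pullback}
\begin{split}
|\Phi^{-1}(\widehat Z)\cap[X,2X]|&\leq\frac{2X}{c_0}\int_{\widehat Z\cap[\Phi(X),\infty)}\frac{dy}y\\
&\leq\frac{120N}{c_0(1-2^{-\alpha})}\left(\frac X{\Phi(X)}\right)^\alpha X^{1-\alpha}\leq\tfrac12NX^{1-\alpha}.
\end{split}
\end{equation}
The last step holds, by \eqref{superlinear}, if $x_2$ is large enough, and this choice does not depend on $Z$.

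Now define
$$Z_{i+1}=Z_0\cup\{x\geq x_2:\Phi(x)\in\widehat Z_i\},\qfor i\geq0.$$
These sets increase with $i$ and are open in $[x_2,\infty)$. They are all sparse, by \eqref{Z0}, \eqref{pullback} and induction. Their union $Z$ is therefore sparse and open in $[x_2,\infty)$, and $Z\subset\widehat Z=\bigcup_i\widehat Z_i$.

Put $G=[x_2,\infty)\setminus Z$. This set is closed and unbounded, and \eqref{regular} holds because $G\cap Z_0=\emptyset$. If $x\in G$, then $\Phi(x)\notin\widehat Z$. This gives both $\Phi(x)\in G$ and \eqref{dense}.

\section{Proof of Lemma~\ref{filllemma}}\label{Sfill}

In this section $c$ and $C$ denote positive constants which depend only on $d$, and $g$, $Q$ and $u$ are as in the statement of the lemma. We need three estimates of a standard kind. We include their proofs because the dependence on the parameters matters. The first is Caccioppoli's inequality.

\begin{lemma}\label{cacc}
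If $v=\max\{u-a,0\}$ and $0<\kappa<1$, then
$$\int_{B(z,(1-\kappa)t)}|\nabla v|^d\leq CQ^{2d}\kappa^{-d}v^*(z,t)^d.$$
\end{lemma}

\begin{proof}
Take $\eta\in C_0^\infty(B(z,t))$ with $0\leq\eta\leq1$, with $\eta=1$ on $B(z,(1-\kappa)t)$, and with $|\nabla\eta|\leq2/(\kappa t)$. The support of $v\eta^d$ avoids the zeros of $g$, so we may use it as a test function. By \eqref{structure},
$$\int\eta^d|\nabla v|^d\leq dQ^2\int v|\nabla\eta|\,\eta^{d-1}|\nabla v|^{d-1}.$$
H\"older's inequality now gives $\int\eta^d|\nabla v|^d\leq(dQ^2)^d\int v^d|\nabla\eta|^d$, and the result follows.
\end{proof}

\begin{lemma}\label{sobolev}
Let $\gamma\in\{d-\frac12,d\}$ and $0<\kappa\leq1$. Suppose that $B$ is a ball of radius $\rho$, and that $V\in W^{1,\gamma}(B)$ is continuous and non-negative. Suppose that $V$ vanishes on a ball of radius $\kappa\rho$ in $B$, that $B(\zeta,\kappa\rho)\subset B$, and that $\max_{S(\zeta,t)}V\geq\ell\geq0$ for $0<t<\kappa\rho$. Then
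$$\int_B|\nabla V|^\gamma\geq c\kappa^{2d}\ell^\gamma\rho^{d-\gamma}.$$
\end{lemma}

\begin{proof}
We may assume that $\rho=1$. Since $V$ vanishes on a set of measure $c\kappa^d$, Poincar\'e's inequality gives $\int_BV^\gamma\leq C\kappa^{-d}\int_B|\nabla V|^\gamma$. Since $\gamma>d-1$, the Sobolev embedding theorem on spheres gives
$$\ell^\gamma\leq C\kappa^{1-d}\int_{S(\zeta,t)}(V^\gamma+|\nabla V|^\gamma),$$
for almost all $t\in(\kappa/2,\kappa)$. We integrate with respect to $t$ and combine the two inequalities.
\end{proof}

\begin{lemma}\label{cover}
There exists $C_1=C_1(d)$ with the following property. Suppose that $u$ takes every value of the interval $I=[y,y+C_1Q]$ on $\overline{B(z,t)}$, and that a set $Y$ meets $S(0,e^x)$ for all $x\in I$. Then there exists $\xi\in B(z,2t)$ with $g(\xi)\in Y$ and $u(\xi)\geq y$.
\end{lemma}

\begin{proof}
Put $B=B(z,t)$ and $F=Y\setminus B(0,e^y)$, and suppose that $F\cap g(2B)=\emptyset$. Both $g(\overline B)$ and $F$ meet $S(0,e^x)$ for all $x\in I$. So the family of paths joining these two sets has modulus at least $c|I|=cC_1Q$, by \cite[Theorem 10.12]{Vai}. Every such path leaves $g(2B)$. Hence, by \cite[Proposition II.10.2 and Theorem II.10.11]{Ric}, this modulus is at most
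$$\capa(g(2B),g(\overline B))\leq Q\capa(2B,\overline B)=CQ.$$
This is impossible if $C_1$ is large.
\end{proof}

We now prove Lemma~\ref{filllemma}. The exponents $b_1,b_2,b_3$ and $b$ will be chosen in that order, and depend only on $d$. Since $Q\geq2$, constants can be absorbed into powers of $Q$. Put
$$\lambda=Q^{b_3}\quad\text{and}\quad\sigma=\lambda R/L.$$
Since $L\geq Q^b$, we can assume that $\sigma\leq R/(100Q)$. Let $D'$ and $D''$ be the balls concentric with $D$ of radii $(1-\frac1{2Q})R$ and $(1-\frac1{4Q})R$ respectively. Put $v=\max\{u-a,0\}$ and
$$h(y)=|G\cap[a+L/2,a+L]\cap(-\infty,y]|.$$
We measure the local growth of $u$ in two ways, by setting
$$\delta(z)=h(u^*(z,3\sigma))-h(u^*(z,\sigma))\quad\text{and}\quad\Delta(z)=v^*(z,12\sigma)-v^*(z,\sigma).$$
The function $h$ is non-decreasing and $1$-Lipschitz, and vanishes below $a+L/2$. Hence $0\leq\delta\leq\Delta$.

First we bound $\Delta$ from above. Fix $z\in D'$, and apply Lemma~\ref{sobolev} with $\gamma=d$ and $\kappa=1/13$ to the function $\max\{v-v^*(z,\sigma),0\}$ on $B(z,13\sigma)$. This function vanishes on $B(z,\sigma)$, and takes the value $\Delta(z)$ at a point of $\overline{B(z,12\sigma)}$. The condition on the spheres about this point holds by the maximum principle. Thus
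$$\Delta(z)^d\leq C\int_{B(z,13\sigma)}|\nabla v|^d.$$
Since $B(z,13\sigma)\subset D''$, it follows from Fubini's theorem, Lemma~\ref{cacc} and (a) that
\begin{equation}\label{above}
\int_{D'}\Delta^d\leq C\sigma^d\int_{D''}|\nabla v|^d\leq CQ^{3d}\sigma^dL^d=CQ^{3d}\lambda^dR^d.
\end{equation}

Next we bound $\delta$ from below, using the smaller exponent $\gamma=d-\frac12$. Let $V(z)$ be the mean of the continuous function $\xi\mapsto h(u^*(\xi,2\sigma))$ over $B(z,\sigma)$. On $\overline{B(z,\sigma)}$ this function takes values between $h(u^*(z,\sigma))$ and $h(u^*(z,3\sigma))$. Hence $V$ is continuously differentiable, and
$$h(u(z))\leq V(z)\leq h(u^*(z,3\sigma))\quad\text{and}\quad|\nabla V(z)|\leq C\delta(z)/\sigma.$$
By (b), $V$ vanishes on a ball of radius $R/(2Q)$ in $D'$. By (c), we have $B(\zeta,R/(2Q))\subset D'$. By (c), (d) and the maximum principle, every sphere centred at $\zeta$ contains a point at which $V\geq L/4$. So Lemma~\ref{sobolev} gives
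\begin{equation}\label{below}
\int_{D'}\delta^\gamma\geq c\sigma^\gamma Q^{-2d}L^\gamma R^{d-\gamma}=cQ^{-2d}\lambda^\gamma R^d.
\end{equation}

We compare these two moments, as in the Paley--Zygmund inequality. By \eqref{above} and \eqref{below}, there exists $b_1\geq1$ such that
$$\frac1{|D'|}\int_{D'}(\delta/\lambda)^\gamma\geq Q^{-b_1}\quad\text{and}\quad\frac1{|D'|}\int_{D'}(\Delta/\lambda)^d\leq Q^{b_1}.$$
Put $b_2=4b_1+4$ and
$$F=\{z\in D':\delta(z)\geq\lambda Q^{-b_2}\text{ and }\Delta(z)\leq\lambda Q^{b_2}\}.$$
The set where $\delta<\lambda Q^{-b_2}$ contributes at most $Q^{-b_2}\leq Q^{-b_1}/4$ to the first mean. On the set where $\Delta>\lambda Q^{b_2}$ we have $(\delta/\lambda)^\gamma\leq Q^{-b_2/2}(\Delta/\lambda)^d$, so this set contributes at most $Q^{b_1-b_2/2}\leq Q^{-b_1}/4$. Since $(\delta/\lambda)^\gamma\leq Q^{db_2}$ on $F$, we deduce that
\begin{equation}\label{Fbig}
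|F|\geq\tfrac12Q^{-b_1-db_2}|D'|.
\end{equation}

Put $r'=12\sigma$. We take the balls of radius $r'$ centred at the points of a maximal $4r'$-separated subset of $F$. Their doubles are pairwise disjoint and lie in $D$. If $b$ is large enough, then $r'\leq Q^bR/L$ and, by \eqref{Fbig}, there are at least $Q^{-b}(R/r')^d$ of these balls.

Finally, we specify that $b_3$ is so large that $\lambda Q^{-b_2}\geq C_1Q+8$. Suppose that $z\in F$. The part of $G\cap[a+L/2,a+L]$ which lies between $u^*(z,\sigma)$ and $u^*(z,3\sigma)$ has measure $\delta(z)\geq C_1Q+8$. So it contains a point $x'$ with
$$u^*(z,\sigma)+2\leq x'\leq u^*(z,3\sigma)-C_1Q-5.$$
Part (i) is now immediate. Part (ii) follows from Lemma~\ref{cover}, with $t=3\sigma$ and $y=x'+5$. Part (iii) holds, provided that $b\geq b_2+b_3$, because
$$u^*(z,12\sigma)\leq\max\{a,u^*(z,\sigma)\}+\Delta(z)\leq x'+Q^{b_2+b_3}.$$

\section{Proof of Lemma~\ref{Elemma}}\label{Sbuild}

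\emph{Choice of constants.} Take $0<\eps<\min\{1/4,d-s\}$. If the hypothesis of part (ii) holds, then we choose $p>q(f)$, and reduce $\eps$, so that
\begin{equation}\label{sprime}
s':=1+\frac{d-1-3\eps}{p'}\geq s,\quad\text{where }p'=1+(1+\eps)\big(2\eps+(1+\eps)(p-1)\big).
\end{equation}
This is possible because $p'\to p$ as $\eps\to0$. Let $G$ be as in Lemma~\ref{growthlemma}, satisfying \eqref{regular} if the hypothesis of part (ii) holds. Let $b$ be as in Lemma~\ref{filllemma}.

Put $Q_m=(4e^9K)^m$. Choose $T\geq6$ so large that, whenever $m\geq1$, $j\geq0$ and $L\geq2^jT^m$, we have
\begin{gather}
96m^2Q_m^b\big(32m^2(j+1)^2\big)^{d-1}\leq(L/Q_m^b)^\eps,\label{T1}\\
3c_0^{-m}L\leq(L/Q_m^b)^{1+\eps}.\label{T2}
\end{gather}
In particular, $96m^2Q_m^b\leq T^m$. Put $P=(2T/c_0)^{(1+\eps)/\eps}$. By \eqref{superlinear}, we can choose $x_0\in G$ such that $x_0\geq\max\{x_1+2,P\}$ and
\begin{equation}\label{x0}
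\Phi(x)\geq Px,\qfor x\geq x_0.
\end{equation}
If the hypothesis of part (iii) holds, then we also require that $J(f)$ meets $S(0,e^y)$ for all $y\geq x_0$.

We say that a ball $B(z,r)$ is \emph{marked}, with \emph{time} $n\geq0$ and \emph{level} $x$, if $x\in G$, $x\geq\Phi^n(x_0)$ and:
\begin{enumerate}[(M1)]
\item $u_n^*(z,e^{-8}r)\leq x-2$;
\item there exists $\xi\in B(z,r/2)$ such that $u_{n+k}(\xi)\geq\Phi^k(x+1)$ for all $k\geq0$;
\item $u_n^*(z,r)\leq x+T^{n+1}$.
\end{enumerate}
The ball $B_0=B(0,e^{x_0+6})$ is marked, with time $0$ and level $x_0$; for (M2) we take $\xi\in Y_0\cap S(0,e^{x_0+5})$.

Suppose that $B=B(z,r)$ is marked, with time $n$ and level $x$. We construct auxiliary balls in $B$, and then marked balls in each auxiliary ball.

\medskip
\emph{Choice of the next time.} For $k\geq0$, put
$$\rho_k=\frac r2+\frac r{2(k+1)}\quad\text{and}\quad H_k(t)=u_{n+k}^*(z,t)-\Phi^k(x).$$
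By (M1), \eqref{upper} and \eqref{shadow}, and by (M2) and \eqref{expand},
\begin{equation}\label{Hbounds}
H_k(e^{-8}r)\leq0\quad\text{and}\quad H_k(\rho_k)\geq c_0^k\,\frac{\Phi^k(x)}{2x}.
\end{equation}
It follows from \eqref{x0} that $H_k(\rho_k)>T^{n+k+1}$ for large $k$. We fix the least $k$ for which this holds; by (M3) we have $k\geq1$. Put
$$m=n+k,\quad Q=Q_m,\quad y=\Phi^{k-1}(x),\quad a=\Phi(y),\quad L_j=2^jH_k(\rho_k).$$
Then $y\in G$, and
\begin{equation}\label{stop}
H_{k-1}(\rho_{k-1})\leq T^m\quad\text{and}\quad L_j\geq2^jT^m,\qfor j\geq0.
\end{equation}

\medskip
\emph{The auxiliary balls.} Let $N\geq1$ be the number of $j\geq0$ such that $L_j<H_k(\rho_{k-1})$. Define $t_j$ by $H_k(t_j)=L_j$, for $0\leq j<N$, so that $t_0=\rho_k$. Put $t_{-1}=e^{-8}r$, $t_N=\rho_{k-1}$ and $w_j=t_{j+1}-t_j$. Then $w_{-1}+\dots+w_{N-1}\leq r$, and
$$\tau:=w_0+\dots+w_{N-1}=\frac r{2k(k+1)}\geq\frac r{4m^2}.$$
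Call $j\in\{0,\dots,N-1\}$ \emph{admissible} if
\begin{equation}\label{admissible}
w_j\geq\frac\tau8\max\left\{\frac{w_{j-1}}r,\ \frac1{(j+1)^2},\ \frac1N\right\}.
\end{equation}
The sum of $w_j$ over the other values of $j$ is at most $\frac\tau8(1+\frac{\pi^2}6+1)<\frac\tau2$.

For admissible $j$, choose $\zeta_j\in S(z,t_j)$ with $u_m(\zeta_j)=a+L_j$. Let $D_j$ be the ball of radius
$$R_j=w_{j-1}+w_j=t_{j+1}-t_{j-1}$$
centred at the point where the segment $[z,\zeta_j]$ meets $S(z,t_{j-1})$. Then $D_j\subset B(z,t_{j+1})\subset B$ and $2D_j\subset2B$.

The intervals $(t_{j-1}-2R_j,t_{j-1}+2R_j)$, with $j$ admissible, cover a set of measure at least $\tau/2$. By Vitali's lemma for finite families, we can select pairwise disjoint intervals among them of total length at least $\tau/6$. The corresponding balls $D_j$ are the \emph{auxiliary balls} in $B$. Summing over these balls, we have
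\begin{equation}\label{sumR}
\Sigma:=\sum R_j\geq\frac\tau{24}\geq\frac r{96m^2}.
\end{equation}
The map $\xi\mapsto|\xi-z|$ sends $2D_j$ into the corresponding interval, and sends $D_j$ onto a set of length at least $R_j$. Hence the doubles of the auxiliary balls are pairwise disjoint, and
\begin{equation}\label{line}
\sum_{D_j\subset B(\xi,t)}R_j\leq2t,\qfor\xi\in\R^d,\ t>0.
\end{equation}

\medskip
\emph{The new marked balls.} We apply Lemma~\ref{filllemma} to each auxiliary ball $D_j$, with $g=f^m$ and $L=L_j$. The map $g$ is $Q$-quasiregular, and $L_j\geq T^m\geq Q^b$. We check the other hypotheses.
\begin{enumerate}[(a)]
\item This holds because $H_k(t_{j+1})\leq2L_j$.
\item We have $H_k(t_{j-1})\leq L_j/2$, by \eqref{Hbounds} in the case that $j=0$. The set $D_j\cap B(z,t_{j-1})$ contains a ball of radius $\frac12\min\{R_j,t_{j-1}\}\geq e^{-9}R_j\geq R_j/Q$.
\item We have $B(\zeta_j,w_j)\subset D_j$ and, by \eqref{admissible}, $R_j\leq33m^2w_j\leq Qw_j$.
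\item This follows from \eqref{dense}, since $a\in\Phi(G)$.
\end{enumerate}
We obtain at least $Q^{-b}(R_j/r')^d$ balls $B'$ in $D_j$, with a common radius $r'$ such that
\begin{equation}\label{gain}
r/r'\geq R_j/r'\geq L_j/Q^b\geq96.
\end{equation}
Each $B'$ is marked, with time $m$ and with the level $x'$ given by the lemma. Indeed, $x'\in G$ and $x'\geq a\geq\Phi^m(x_0)$. Properties (M1) and (M3) follow from parts (i) and (iii) of Lemma~\ref{filllemma}, and (M2) follows from part (ii) with $Y=Y_0$.

\medskip
\emph{The set $E$ and the measure $\mu$.} Starting from $B_0$ and repeating this construction, we obtain a tree of balls whose generations are alternately marked and auxiliary. Within each generation the doubles are pairwise disjoint. The radii do not increase along any branch, and they tend to zero. Let $E$ be the set of points which lie in the closure of a ball of every generation.

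Give $B_0$ mass one. Divide the mass of a marked ball among its auxiliary balls in proportion to their radii, and divide the mass of an auxiliary ball equally among its marked balls. This defines a probability measure $\mu$ on $E$. Writing $\mu(B)$ for the mass of a ball in the tree, we have
\begin{equation}\label{masses}
\frac{\mu(D_j)}{R_j}=\frac{\mu(B)}\Sigma\leq96m^2\frac{\mu(B)}r\quad\text{and}\quad\mu(B')\leq Q^b\left(\frac{r'}{R_j}\right)^d\mu(D_j).
\end{equation}

By \eqref{shadow}, the point $\xi$ in (M2) satisfies $u_i(\xi)\geq\Phi^i(x_0)\geq\varphi^i(x_0-2)$ for all $i\geq n$. By \eqref{upper}, we then have $u_i(\xi)\geq\varphi^i(x_0-2)$ for all $i\geq0$. So every marked ball meets the closed set
$$\{\xi:|f^i(\xi)|\geq M^i(e^{x_0-2},f)\text{ for all }i\geq0\}\subset A(f),$$
and therefore $E\subset A(f)$.

Under the hypothesis of part (iii) we can also take $Y=J(f)$ in Lemma~\ref{filllemma}(ii). Since $J(f)$ is completely invariant, every marked ball other than $B_0$ then meets $J(f)$. Since $J(f)$ is closed, this proves part (iii).

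From here on, $c$ and $C$ denote positive constants which may depend on all the choices made before the construction, but not on the ball. By \eqref{admissible} we have $r/R_j\leq32m^2(j+1)^2$. Hence, by \eqref{masses}, \eqref{T1} and \eqref{gain},
$$\frac{\mu(B')}{(r')^d}\leq96m^2Q^b\left(\frac r{R_j}\right)^{d-1}\frac{\mu(B)}{r^d}\leq\left(\frac r{r'}\right)^\eps\frac{\mu(B)}{r^d}.$$
By induction, every marked ball satisfies
\begin{equation}\label{markedmass}
\mu(B)\leq Cr^{d-\eps}.
\end{equation}
If $\xi\in E\cap\overline B$, then $B(\xi,r)\subset2B$, and so $\mu(B(\xi,r))\leq\mu(B)$. Since $d-\eps>s$, this proves part (i).

\medskip
\emph{The size of the auxiliary balls.} We now assume the hypothesis of part (ii), and show that the auxiliary balls are not too small. This is the only place where the upper bound on the growth is used.

By \eqref{Hbounds} we have $a\leq2xc_0^{-m}L_0$. Since $x'\leq a+L_j$, it follows from \eqref{T2} and \eqref{gain} that
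$$x'/x\leq3c_0^{-m}L_j\leq(r/r')^{1+\eps}.$$
By induction, every marked ball satisfies
\begin{equation}\label{level}
x\leq Cr^{-1-\eps}.
\end{equation}

By \eqref{x0} we have $y\geq\Phi^{m-1}(x_0)\geq P^m$, and so $(2T/c_0)^m\leq y^{\eps/(1+\eps)}$. On the other hand, \eqref{stop} and \eqref{Hbounds}, with $k-1$ in place of $k$, give $y\leq(2T/c_0)^mx$. Together these show that
\begin{equation}\label{small}
y\leq x^{1+\eps}\quad\text{and}\quad(2T/c_0)^m\leq x^\eps.
\end{equation}
In particular, $T^m+2\leq x^\eps<y$.

By \eqref{stop}, we have $u_{m-1}\leq y+T^m$ on $B(z,\rho_{k-1})$. So \eqref{upper}, \eqref{shadow} and \eqref{regular} give
$$2^{N-1}L_0<H_k(\rho_{k-1})\leq\Phi(y+T^m+2)\leq a\exp(x^\eps y^{p-1}).$$
Also $a\leq2xc_0^{-m}L_0\leq x^{1+\eps}L_0$. Taking logarithms, we obtain
$$N\leq Cx^{\eps+(1+\eps)(p-1)}.$$
Since $m^2\leq T^m\leq x^\eps$, we deduce from \eqref{admissible} and \eqref{level} that
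$$R_j\geq\frac r{32m^2N}\geq cr^{p'},$$
where $p'$ is as in \eqref{sprime}. Moreover, $96m^2Q^b\leq T^m\leq x^\eps\leq Cr^{-2\eps}$. Hence, by \eqref{masses} and \eqref{markedmass},
\begin{equation}\label{auxmass}
Q^b\frac{\mu(D_j)}{R_j}\leq Cr^{d-1-3\eps}\leq CR_j^{s'-1}.
\end{equation}

\medskip
\emph{Proof of part (ii).} Suppose that $\xi\in E$ and $0<t\leq1$. Among the balls of the tree whose closures contain $\xi$, let $\Omega$ be the last whose radius is at least $t$. Then $B(\xi,t)\subset2\Omega$, and so $E\cap B(\xi,t)\subset\overline\Omega$.

The child of $\Omega$ whose closure contains $\xi$ has radius less than $t$. The same is true of any other child whose closure meets $B(\xi,t)$, because $\xi$ lies outside its double. So all these children lie in $B(\xi,3t)$.

Suppose first that $\Omega$ is marked, and let $D_j$ be the child whose closure contains $\xi$, so that $R_j<t$. All the children have the same ratio of mass to radius. Hence, by \eqref{line} and \eqref{auxmass},
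$$\mu(B(\xi,t))\leq6t\,\frac{\mu(D_j)}{R_j}\leq CtR_j^{s'-1}\leq Ct^{s'}.$$

Suppose next that $\Omega=D_j$ is auxiliary, so that $t\leq R_j$. At most $(3t/r')^d$ of its children lie in $B(\xi,3t)$. Hence, by \eqref{masses} and \eqref{auxmass}, and since $s'\leq d$,
$$\mu(B(\xi,t))\leq3^dQ^b\mu(D_j)\left(\frac t{R_j}\right)^d\leq CR_j^{s'}\left(\frac t{R_j}\right)^d\leq Ct^{s'}.$$
Since $s'\geq s$, part (ii) follows, and Lemma~\ref{Elemma} is proved.

\begin{thebibliography}{99}

\bibitem{Bar} K. Bara\'nski, Hausdorff dimension of hairs and ends for entire maps of finite order, \emph{Math. Proc. Cambridge Philos. Soc.} 145 (2008), 719--737.

\bibitem{B06} W. Bergweiler, Fixed points of composite entire and quasiregular maps, \emph{Ann. Acad. Sci. Fenn. Math.} 31 (2006), 523--540.

\bibitem{B10} W. Bergweiler, Karpi\'nska's paradox in dimension 3, \emph{Duke Math. J.} 154 (2010), 599--630.

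\bibitem{B12} W. Bergweiler, On the packing dimension of the Julia set and the escaping set of an entire function, \emph{Israel J. Math.} 192 (2012), 449--472.

\bibitem{BDF} W. Bergweiler, D. Drasin and A. Fletcher, The fast escaping set for quasiregular mappings, \emph{Anal. Math. Phys.} 4 (2014), 83--98; arXiv:1308.2860.

\bibitem{BH} W. Bergweiler and A. Hinkkanen, On semiconjugation of entire functions, \emph{Math. Proc. Cambridge Philos. Soc.} 126 (1999), 565--574.

\bibitem{BK} W. Bergweiler and B. Karpi\'nska, On the Hausdorff dimension of the Julia set of a regularly growing entire function, \emph{Math. Proc. Cambridge Philos. Soc.} 148 (2010), 531--551.

\bibitem{BKS} W. Bergweiler, B. Karpi\'nska and G. M. Stallard, The growth rate of an entire function and the Hausdorff dimension of its Julia set, \emph{J. London Math. Soc.} (2) 80 (2009), 680--698.

\bibitem{BN} W. Bergweiler and D. A. Nicks, Foundations for an iteration theory of entire quasiregular maps, \emph{Israel J. Math.} 201 (2014), 147--184.

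\bibitem{BR} W. Bergweiler and L. Rempe, The escaping set in transcendental dynamics, arXiv:2507.11370.

\bibitem{BT} W. Bergweiler and A. Tsantaris, Hausdorff dimension in quasiregular dynamics, arXiv:2205.03626.

\bibitem{Bis} C. J. Bishop, A transcendental Julia set of dimension 1, \emph{Invent. Math.} 212 (2018), 407--460.

\bibitem{Fal} K. Falconer, \emph{Techniques in Fractal Geometry}, Wiley, 1997.

\bibitem{HKM} J. Heinonen, T. Kilpel\"ainen and O. Martio, \emph{Nonlinear Potential Theory of Degenerate Elliptic Equations}, Oxford University Press, 1993.

\bibitem{McM} C. McMullen, Area and Hausdorff dimension of Julia sets of entire functions, \emph{Trans. Amer. Math. Soc.} 300 (1987), 329--342.

\bibitem{NS} D. A. Nicks and D. J. Sixsmith, Hollow quasi-Fatou components of quasiregular maps, \emph{Math. Proc. Cambridge Philos. Soc.} 162 (2017), 561--574.

\bibitem{Ric} S. Rickman, \emph{Quasiregular Mappings}, Springer, 1993.

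\bibitem{RS05} P. J. Rippon and G. M. Stallard, Dimensions of Julia sets of meromorphic functions, \emph{J. London Math. Soc.} (2) 71 (2005), 669--683.

\bibitem{RS12} P. J. Rippon and G. M. Stallard, Fast escaping points of entire functions, \emph{Proc. London Math. Soc.} (3) 105 (2012), 787--820.

\bibitem{Sch} H. Schubert, \emph{\"Uber die Hausdorff-Dimension der Juliamenge von Funktionen endlicher Ordnung}, Dissertation, Kiel, 2007.

\bibitem{Six} D. J. Sixsmith, Functions of genus zero for which the fast escaping set has Hausdorff dimension two, \emph{Proc. Amer. Math. Soc.} 143 (2015), 2597--2612.

\bibitem{Sta} G. M. Stallard, The Hausdorff dimension of Julia sets of entire functions IV, \emph{J. London Math. Soc.} (2) 61 (2000), 471--488.

\bibitem{Vai} J. V\"ais\"al\"a, \emph{Lectures on $n$-Dimensional Quasiconformal Mappings}, Lecture Notes in Mathematics 229, Springer, 1971.

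\end{thebibliography}
\end{document}
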